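\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}[section]

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bP{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\se{\mathsf{e}}
\def\sa{\mathsf{a}}
\def\sN{\mathsf{N}}
\def\sS{\mathsf{S}}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Blow-up for density-dependent viscosity]{Finite-time blow-up for forced Stokes and Navier--Stokes systems with density-dependent viscosity in two dimensions}
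\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two-dimensional inhomogeneous incompressible Navier--Stokes system can develop a singularity in finite time for every smooth, positive, nonconstant viscosity law. The fluid starts at rest, its initial density is smooth and arbitrarily close to a positive constant, and the force belongs to $C([0,T];L^q)$ for some $q>2$. For constant viscosity, such data produce a global regular solution by the theorem of Ladyzhenskaya and Solonnikov. As the singular time is approached, the Dini integral of the mean oscillation of the viscosity diverges, and the Lipschitz norm of the velocity is not integrable in time. The same holds for the stationary Stokes system with transported viscosity.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\bR^2$ be a bounded smooth domain. This paper concerns the inhomogeneous incompressible Navier--Stokes system
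\begin{equation}\label{NS}
\left\{
\begin{aligned}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \dv u=0&\quad\text{in }(0,T)\times\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)-\dv(2\mu(\rho)\bD u)+\nabla p=f&\quad\text{in }(0,T)\times\Omega,\\
u=0&\quad\text{on }(0,T)\times\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\bD u=(Du+Du^\top)/2$ and the viscosity law $\mu:(0,\infty)\to(0,\infty)$ is smooth.

At each time, $(u,p)$ solves a stationary Stokes system with the variable coefficient $\mu(\rho)$. For such systems, Choi and Dong \cite[Theorem 1.4 and Remark 1.5]{CD} proved that $Du$ and $p$ are continuous up to the boundary when the coefficients have Dini mean oscillation and the right-hand side is in $L^q$, with $q$ larger than the dimension. A regular viscosity thus gives a Lipschitz velocity, and a Lipschitz velocity keeps the viscosity regular. The constant in the first implication depends on the regularity of the viscosity, so this reasoning closes only for a short time. The question is whether regularity nevertheless persists for all time in two dimensions.

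It does when $\mu$ is constant. Ladyzhenskaya and Solonnikov \cite{LS} proved that for regular initial data with positive density and every $f\in L^q((0,T)\times\Omega)$, $q>2$, there is a unique strong solution on $[0,T]$, and its density remains $C^1$. See \cite{DM,HSWZ} for rough data. For variable viscosity, Lions \cite{Li} constructed global weak solutions and raised the question of their regularity in two dimensions, and Desjardins \cite{De} improved their Sobolev regularity when the viscosity is nearly constant. Strong solutions exist locally in time \cite{CK}. Global regularity has been proved under various smallness assumptions \cite{AZ,GG,HW,LZ,PZ}, and the problem for large data is recorded as open in \cite{LZ}. For recent work on weak solutions, see \cite{PW}.

We prove that the theorem of Ladyzhenskaya and Solonnikov fails for every nonconstant viscosity law. To our knowledge, this is the first finite-time singularity for \eqref{NS} in two dimensions that arises from smooth initial data and a force in the classical strong solution class. The singular solution is forced, and we do not settle the case $f=0$; see Remark \ref{rmk2}.

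In our construction a layer of slightly more viscous fluid is pinched off into a double wedge. There are three ingredients. The first is an exact self-similar solution of the Stokes system with transported viscosity, which is a double wedge at large distances and has a cusp at the origin. The wedge amplifies strain: the cusp region can be stretched and compressed by large factors while the fluid at unit distance hardly moves. This motion is reversible, so by itself it makes no progress. The second ingredient breaks the reversibility. A weak shear, applied while the fluid is strongly stretched, becomes a shear of unit size when the stretching is undone. With three such shears we replace a smooth neck of the layer by a neck half as long, using a force whose $L^2$ norm is bounded by a power of that length. The third ingredient removes all accumulated errors exactly, so that the cycle can be repeated infinitely often in finite time.

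Several ideas come from other settings. Singular stresses at wedges are classical in elasticity \cite{Bo}, as is the reversibility of Stokes flow \cite{Pu}. Extracting a leading hyperbolic strain from a singular integral, and reducing to an ordinary differential equation for slowly varying profiles, follows Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{El}. Blow-up through infinitely many stages, with a force that stays in a well-posedness class, was obtained for the three-dimensional Euler equations by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, by a different mechanism.

The main theorems are stated below and proved in Section \ref{Sec2}. Three auxiliary lemmas are proved in the Appendix.

We write $B_r=B_r(0)$ and $\Omega_r(x)=\Omega\cap B_r(x)$, and $(h)_U$ is the average of $h$ over $U$. The following notion was introduced in \cite{DK} and is the hypothesis used in \cite{CD}.

\begin{definition}
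The mean oscillation of $h\in L^1(\Omega)$ is
$$
\omega_h(r)=\sup_{x\in\overline\Omega}\big(|h-(h)_{\Omega_r(x)}|\big)_{\Omega_r(x)}.
$$
The function $h$ has \emph{Dini mean oscillation} if $\int_0^1\omega_h(r)r^{-1}\,dr<\infty$.
\end{definition}

\begin{theorem}\label{M1}
Suppose that $\mu$ is not constant. Let $k\ge3$ be an integer and $\ep_0>0$. There exist $q>2$, constants $C_0,c_0,r_0>0$, and a positive function $\rho_0\in C^\infty(\overline\Omega)$, depending only on $x_2$, with
$$
\operatorname{osc}\rho_0+\operatorname{osc}\mu(\rho_0)\le\ep_0,
$$
such that the following holds. For every $T>0$ there is a force
$$
f\in C([0,T];L^q(\Omega)^2),\qquad \sup_{0\le t\le T}\|f(t)\|_{L^q(\Omega)}\le C_0(T^{-1}+T^{-2}),
$$
for which \eqref{NS} has a classical solution with $(\rho,u)|_{t=0}=(\rho_0,0)$ and $\rho,u\in C^k([0,T)\times\overline\Omega)$ that blows up at time $T$ in the following sense.
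\begin{enumerate}[$(a)$]
\item For $h=\rho$ and for $h=\mu(\rho)$, we have $\liminf_{t\to T}\omega_{h(t)}(r)\ge c_0$ for all $r\in(0,r_0]$. In particular,
$$
\lim_{t\to T}\int_0^1\frac{\omega_{h(t)}(r)}{r}\,dr=\infty.
$$
\item We have
$$
\lim_{t\to T}\|D\rho(t)\|_{L^2(\Omega)}=\infty,\qquad \int_0^T\|Du(t)\|_{L^\infty(\Omega)}\,dt=\infty.
$$
\end{enumerate}
\end{theorem}

\begin{remark}
By Lemma \ref{A3}, this is the only strong solution with the given data. Hence no strong solution exists on $[0,T]$. Taking $T$ large shows that an arbitrarily small force in $L^\infty_tL^q_x$ can produce the singularity.
\end{remark}

\begin{remark}\label{rmk2}
The exponent $q$ given by the proof is close to $2$ and depends on the viscosity contrast. The force is continuous on $[0,T)\times\overline\Omega$ and tends to zero in $L^q$ as $t\to T$, but we do not claim that it is bounded. Blow-up with a smooth force, or with no force, is not proved here.
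\end{remark}

Inertia plays no role in the mechanism, and Theorem \ref{M1} follows from a result on the Stokes system. Fix an even function $M\in C_0^\infty((-1,1))$ with $0\le M\le1$, $M(0)=1$, and $\int M=\pi/2$. Let $\bP$ be the Leray projection on $\bR^2$, and set
$$
\cL_\nu u=\dv\big(2(1+\nu)\bD u\big).
$$

\begin{theorem}\label{M2}
Let $k\ge3$. For every sufficiently small $\delta>0$ there exist $q>2$, $T>0$, $c_1>0$, and $\nu,u\in C^k([0,T)\times\bR^2)$, with $u$ supported in a fixed ball, such that
$$
\partial_t\nu+u\cdot\nabla\nu=0,\qquad \dv u=0,\qquad \nu(0,x)=\delta M(x_2),\qquad u(0,x)=0,
$$
and the following hold.
\begin{enumerate}[$(a)$]
\item The force $f=-\bP\cL_\nu u$ in the Stokes system $-\cL_\nu u+\nabla p=f$ satisfies
$$
\|f(t)\|_{L^q(\bR^2)}+\|(\partial_tu+u\cdot\nabla u)(t)\|_{L^\infty(\bR^2)}\to0\quad\text{as }t\to T.
$$
\item For each $R\in(0,1/2]$ and all $t$ sufficiently close to $T$, both $\{\nu(t)=0\}$ and $\{\nu(t)\ge\delta/2\}$ meet $B_R\setminus B_{R/2}$ in a set of measure at least $c_1R^2$.
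\end{enumerate}
\end{theorem}

\section{Proofs of the main theorems}\label{Sec2}

\begin{notation}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may always depend on $k$ and $M$. The letter $c$ denotes a small positive constant that may change from line to line. We fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The flow of a stream function $\psi$ means the flow of $\nabla^\perp\psi=(-D_2\psi,D_1\psi)$.
\end{notation}

\subsection{Proof of Theorem \ref{M2}}
The proof rests on two lemmas. The first provides the self-similar solution.

\begin{lemma}\label{L1}
Let $\delta>0$ be sufficiently small, $\beta=\delta^{-2}$, and $\kappa=2/(\beta-1)$. There exist $\gamma,R_0\in(0,1)$ and functions
$$
\Psi\in C^{1,1}(\bR^2)\cap C^{k+3}(\bR^2\setminus\{0\}),\qquad Y_*\in C^{k+3}\big((\bR\setminus\{0\})\times[-2,2]\big),
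$$
where $Y_*(y_1,\xi)$ is even in $y_1$ and odd in $\xi$, and $0<\partial_\xi Y_*\le|y_1|/2$, with the following properties. Set $\Psi_1=\Psi+y_1y_2$. Let $\nu_*=\delta M(\xi)$ on the graph $y_2=Y_*(y_1,\xi)$, and $\nu_*=0$ off these graphs. The constants below may depend on $\delta$.
\begin{enumerate}[$(i)$]
\item The graphs are tangent to $\beta y-\nabla^\perp\Psi$, and $\cL_{\nu_*}\nabla^\perp\Psi$ is a gradient in $\mathcal D'(\bR^2)$.
\item We have $\partial_\xi Y_*\gtrsim|y_1|$ for $|y_1|\ge1$. For $y\ne0$ and $i=0,1,2$,
$$
|D^i\Psi|\lesssim\frac{|y|^{2-i}}{(1+|y|)^{\gamma}},\qquad
(1+|y|)^\gamma|D^3\Psi|+|D\nu_*|\lesssim\frac{1+|y|^{-\kappa}}{|y|}.
$$
\item Let $0<R\le R_0$ and $\vt=R^\kappa$. Then
\begin{gather}
\|D^2\Psi_1\|_{L^\infty(B_R)}\lesssim\vt^{3/4},\label{ss1}\\
\big\||D^3\Psi|+|D\nu_*||D^2\Psi_1|+|D_1\nu_*|\big\|_{L^2(B_R)}\lesssim\vt^{1/4}.\label{ss2}
\end{gather}
Moreover, on the set where $1/2\le|s|\le1$, $|\eta|\le3|s|^{1+\kappa}$, and $|\xi|\le2$,
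\begin{equation}\label{ss3}
\Big\|\frac{\Psi_1(Rs,R\vt\eta)}{R^2\vt}\Big\|_{C^{k+3}}+\Big\|\frac{Y_*(Rs,\xi)}{R\vt}-\xi|s|^{1+\kappa}\Big\|_{C^{k+3}}\lesssim\vt^{3/4}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\bR^2$ with $\bC$ and let $\partial,\bar\partial$ be the Wirtinger derivatives. The curl of $\cL_\nu\nabla^\perp\psi$ equals $16\re\partial^2((1+\nu)\bar\partial^2\psi)$. The Stokes system is therefore equivalent to
\begin{equation}\label{bih}
\partial^2\bar\partial^2\psi=-\re\partial^2\tau,\qquad \tau=\nu\,\bar\partial^2\psi.
\end{equation}
The function $\Gamma(z)=\bar z/(\pi z)$ is a fundamental solution of $\bar\partial^2$, so $-\re\Gamma*\tau$ solves the first equation when $\tau$ has compact support. Put $\psi_0=-y_1y_2$, and note that $\bar\partial^2\psi_0=-i/2$. We find $\tau$ by a fixed point argument. In Steps 1--4, all constants are independent of $\delta$.

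\emph{Step 1. The unknowns.}
Let $N=k+5$. For functions of $(\theta,\eta)\in\bR^2$ and $j\in\bR$, set
$$
\|F\|_j=\|F\|_{H^N((j-1,j+1)\times(-20,20))},\qquad w(j)=\min\{1,e^{\kappa j}/\delta\}^{3/4}.
$$
Let $\cC$ be the set of pairs $a:\bR\to\bR$, $W:\bR^2\to\bC$ such that $W$ is supported in $\{|\eta|\le2\}$, $W(\theta,-\eta)=-\overline{W(\theta,\eta)}$, and
$$
\|a-1\|_{W^{N+3,\infty}(\bR)}\le\tfrac12,\qquad \|W+\tfrac i2M(\eta)\|_j\le\delta^{1/2}w(j)\quad\text{for all }j.
$$
This is a nonempty compact convex subset of $C_{\rm loc}(\bR)\times L^2_{\rm loc}(\bR^2)$.

Given $a$, we define the slope $m(\theta)$ of the layer and the strain rate $E(\theta)$ at distance $e^\theta$ by
\begin{equation}\label{ode}
m'=\frac{2E}{\beta-E}\,m,\qquad E'=-\delta amE,\qquad (me^{-\kappa\theta},E)\to(1,1)\quad\text{as }\theta\to-\infty.
\end{equation}
The integral equations for $(me^{-\kappa\theta},E)$ define a contraction near $-\infty$. The solution is global because $0<E\le1$, and it depends continuously on $a$. Since $dE/dm=-\delta a(\beta-E)/2$, we have $1-E\approx m/\delta$. Thus $m\lesssim\delta$ everywhere, and $m\approx\delta$ where $E\le1/2$. Where $E\ge1/2$,
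$$
0\le\kappa-\frac{2E}{\beta-E}\lesssim\delta m\lesssim\frac{m'}{\delta},\qquad\text{so that}\qquad 0\le\kappa\theta-\log m\lesssim\frac m\delta.
$$
Also $m\le e^{\kappa\theta}$ everywhere. It follows that, for $1\le i\le N+4$,
\begin{equation}\label{mE}
m\approx\min\{e^{\kappa\theta},\delta\},\qquad |(\log m)^{(i)}|\lesssim\delta^2,\qquad |(\log E)^{(i)}|\lesssim\delta m.
\end{equation}
Because $w\approx(m/\delta)^{3/4}$ and $\delta^2E\approx m'/m$, we also have
\begin{equation}\label{intw}
\int_{-\infty}^j\delta^2Ew\,d\theta\lesssim w(j).
\end{equation}

\emph{Step 2. The stream function.}
Choose a function $\langle y\rangle$ that is smooth away from the origin, homogeneous of degree one, even in each variable, equal to $|y_1|$ for $|y_2|\le|y_1|$, and satisfies $|y|/2\le\langle y\rangle\le|y|$. Set $\theta(y)=\log\langle y\rangle$. In the cone $|y_2|<y_1$ we use the coordinates $\theta=\log y_1$ and $\eta=y_2/(y_1m(\theta))$. Define
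$$
\tau=\delta E(\theta)W(\theta,\eta)
$$
in this cone, extend it by $\tau(-y)=\tau(y)$, and set $\tau=0$ elsewhere. The quadratic Taylor term of $\Gamma(y-z)$ in $z$ is
$$
\Gamma_2(z,y)=\frac1\pi\Big(\frac{z^2\bar y}{y^3}-\frac{|z|^2}{y^2}\Big).
$$
Let $\chi_+$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Write $\Gamma_0(z,y)=\frac12(\Gamma(y-z)+\Gamma(y+z))-\Gamma(y)$, and define
\begin{align*}
\Psi^\flat(z)&=-\re\int\Big[\Gamma_0(z,y)-\big(1-\chi_+(\theta(y)-\theta(z))\big)\Gamma_2(z,y)\Big]\tau(y)\,dy,\\
I(\theta)&=-\frac2\pi\im\int\chi_+(\theta(y)-\theta)\frac{\bar y}{y^3}\,\tau(y)\,dy.
\end{align*}
The integrals converge because $\tau$ is bounded, $\int_{B_1}|\tau||y|^{-2}\,dy<\infty$, and $\Gamma_0-\Gamma_2=O(|z|^4/|y|^4)$ for $|y|\ge2|z|$. The symmetry $\tau(\bar y)=-\overline{\tau(y)}$ shows that $\Psi^\flat$ is odd in each variable and that
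\begin{equation}\label{true}
(1-I(\theta))\psi_0+\Psi^\flat=\psi_0-\re\int(\Gamma_0-\Gamma_2)(\cdot,y)\tau(y)\,dy.
\end{equation}
The right-hand side solves the first equation of \eqref{bih} in $\mathcal D'(\bR^2)$. We set
$$
\Psi=E(\theta)\psi_0+\Psi^\flat,\qquad \tilde a=\frac{I'}{\delta mE}.
$$
On the right half of the support of $\tau$ we have $dy=y_1^2m\,d\theta\,d\eta$ and $\bar y/y^3=y_1^{-2}(1+O(\delta))$. Since $\int M=\pi/2$,
$$
\tilde a(\theta)=-\int\chi_+'(\theta'-\theta)\frac{(mE)(\theta')}{(mE)(\theta)}\big(1+O(\delta^{1/2})\big)\,d\theta',
$$
where the error term depends on $\theta'$ but not on $\theta$. By \eqref{mE},
\begin{equation}\label{atilde}
\|\tilde a-1\|_{W^{N+3,\infty}}\lesssim\delta^{1/2}.
\end{equation}

\emph{Step 3. Estimates on an annulus.}
Let $A_j=\{|\theta(y)-j|<1\}$. We claim that
\begin{equation}\label{key}
\|D^2\Psi-ED^2\psi_0\|_j+\sup_{A_j}\Big(|D^2\Psi-ED^2\psi_0|+\frac{|D\Psi-ED\psi_0|}{|y|}\Big)\lesssim\delta^{3/2}(Ew)(j).
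\end{equation}
Take $e^j$ as the unit of length and put $\tau_j=\chi((\theta-j)/3)\tau$. For $z\in A_j$, the kernel that represents $\Psi^\flat+\re\Gamma*\tau_j$ in terms of $\tau$ is $O(\min\{1,|y|^{-4}\})$, together with its $z$-derivatives. The integral of $|\tau|$ over $A_i$ is $O(\delta(mE)(i)e^{2(i-j)})$. Summing over $i$ and using \eqref{mE}, we get
\begin{equation}\label{far}
\|\Psi-E(j)\psi_0+\re\Gamma*\tau_j\|_{C^{N+2}(A_j)}\lesssim\delta(mE)(j).
\end{equation}

In the stretched variables $(y_1,y_2/m(j))$ we can write
$$
\tau_j=\delta E(j)(iF+F_1),\qquad \|F\|_{C^{N+3}}\lesssim1,\qquad \|F_1\|_{H^N(\bR^2)}\lesssim\delta^{1/2}w(j),
$$
where $F$ is real and supported in a fixed ball. The operator $D^2\Gamma*{}$ is a bounded Fourier multiplier, and a linear change of variables does not alter the bound of its symbol. Hence $D^2\Gamma*F_1$ obeys the same $H^N$ bound as $F_1$ in the stretched variables.

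The symbol of $\im\Gamma*{}$ is a multiple of $\zeta_1\zeta_2/|\zeta|^4$. In the stretched variables, the symbol of $D^2\im\Gamma*{}$ is therefore bounded by
$$
C\min\{1,m(j)|\zeta_1/\zeta_2|\}\le Cm(j)^{3/4}|\zeta_1/\zeta_2|^{3/4}.
$$
Since $|\hat F(\zeta)|\lesssim(1+|\zeta|)^{-N-3}$, Fourier inversion bounds the $C^N$ norm of $D^2\im\Gamma*F$ in these variables by $Cm(j)^{3/4}\lesssim\delta^{1/2}w(j)$.

Together with \eqref{far}, \eqref{mE}, and the Sobolev embedding, this gives the bounds for second derivatives in \eqref{key}. The bound for the first derivatives follows because $D(\Psi-E(j)\psi_0)$ is odd and $A_j$ is connected and symmetric.

\emph{Step 4. The transport equation and the fixed point.}
In the cone, write
$$
\nabla^\perp\Psi=E\,(y_1,-y_2)+y_1(g_1,mg_2).
$$
As $D_1\Psi=0$ on $\{y_2=0\}$, we have $g_2=\int_0^\eta(D_{12}\Psi+E)\,d\eta'$. So \eqref{key} yields $\|g_1\|_j+\|g_2\|_j\lesssim\delta^{3/2}(Ew)(j)$. By \eqref{ode}, the integral curves of $\beta y-\nabla^\perp\Psi$ in $\{|\eta|<20\}$ solve
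$$
\frac{d\eta}{d\theta}=G:=\frac{(2E+g_1)\eta-g_2}{\beta-E-g_1}-\frac{2E\eta}{\beta-E},\qquad \|G\|_j\lesssim\delta^{3/2}\delta^2(Ew)(j).
$$
Lemma \ref{A1} and \eqref{intw} give a solution of $\partial_\theta\xi+\chi(\eta/10)G\,\partial_\eta\xi=0$, odd in $\eta$, with
\begin{equation}\label{xi}
\|\xi-\eta\|_j\lesssim\delta^{3/2}w(j).
\end{equation}
Set $\tilde W=M(\xi)E^{-1}\bar\partial^2\Psi$. It has the support and symmetry required in $\cC$, and \eqref{key} and \eqref{xi} give
$$
\|\tilde W+\tfrac i2M(\eta)\|_j\lesssim\delta^{3/2}w(j).
$$
In view of \eqref{atilde}, the map $(a,W)\mapsto(\tilde a,\tilde W)$ sends $\cC$ into itself when $\delta$ is small.

This map is continuous. Indeed, along a convergent sequence in $\cC$, the functions $m,E,I'$, and $\Psi$ converge locally uniformly by dominated convergence. The uniform bounds then give local convergence of $D^2\Psi$ and $G$, and every limit of the functions $\xi$ is the unique solution provided by Lemma \ref{A1}. The Schauder--Tychonoff theorem yields a fixed point.

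At the fixed point, $I'=-E'$ and $I(-\infty)=0$, so $E=1-I$. Hence $\Psi$ is the function in \eqref{true}. Let the graphs $y_2=Y_*(y_1,\xi)$ be the level curves of $\xi$, extended evenly in $y_1$. Then $W=\tilde W$ says that $\tau=\nu_*\bar\partial^2\Psi$. This proves $(i)$.

\emph{Step 5. The remaining bounds.}
Constants may now depend on $\delta$. The stated regularity follows from $H^N\subset C^{k+3}$. By \eqref{xi}, $\partial_\xi Y_*/(m|y_1|)$ lies between $1/2$ and $2$. Furthermore, $|D_1\nu_*|\lesssim|y|^{-1}$ and $|D\nu_*|\lesssim(m|y|)^{-1}$, and the support of $\nu_*$ fills a fraction $O(m(j))$ of $A_j$.

The decomposition in Step 3 gives $|y||D^3\Psi|\lesssim E/m$. In the unstretched variables of that step, it also gives
$$
\|D^3\Psi\|_{L^2(A_j)}\lesssim m(j)+\|D_1F\|_{L^2}+\|DF_1\|_{L^2}\lesssim m(j)^{1/2}+m(j)^{3/4-1/2},
$$
and the norm on the left does not depend on the unit of length.

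For $\theta\ge0$ we have $m\approx\delta$, so $E\le e^{-\gamma\theta}$ for some $\gamma\in(0,1)$. As $\theta\to-\infty$, both $1-E$ and $me^{-\kappa\theta}-1$ are $O(e^{\kappa\theta})$, with their derivatives. These facts, \eqref{key}, and summation over annuli give $(ii)$, \eqref{ss1}, and \eqref{ss2}. Finally, \eqref{ss3} follows from \eqref{xi} and the identity $\Psi_1=y_1^2m\int_0^\eta(1-E-g_1)\,d\eta'$.
\end{proof}

From now on $\delta$ is fixed and constants may depend on it. For any positive function $\lambda(t)$, put $r=\lambda^\beta$, $\se=\dot\lambda/\lambda$, and
$$
\nu^\lambda(x)=\nu_*(x/r),\qquad \psi^\lambda(x)=\se\,r^2\Psi(x/r)=-\se\,x_1x_2+\psi_1^\lambda(x),\qquad u^\lambda=\nabla^\perp\psi^\lambda.
$$
Along the flow of $u^\lambda$, the point $y=x/r$ satisfies $\dot y=\se(\nabla^\perp\Psi-\beta y)$. By Lemma \ref{L1} $(i)$, $\nu^\lambda$ is transported by $u^\lambda$, and $\cL_{\nu^\lambda}u^\lambda=\nabla p^\lambda$ for some $p^\lambda$.

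We next define states in which the cusp is replaced by a regular neck. For a large integer $n$, let
$$
\ell=2^{-n},\qquad \ep=\ell^\kappa,\qquad \sigma=\ep^{-\alpha},\qquad \lambda_n=\ep^{1/4},\qquad \vt_n=\ep^{1/2}.
$$

\begin{notation}
We write $A\preceq B$ if $A\le C\sigma^{C'}B$, where $C$ is independent of $n$ and $C'$ depends only on $k$. Thus every fixed power of $n$ is $\preceq1$. Only finitely many exponents $C'$ occur, and $\alpha\in(0,1/100)$ is fixed so that $\alpha C'\le1/100$ for all of them.
\end{notation}

We only use values $\ep^{7/16}\le\lambda\le\sigma\lambda_n$, and we work in the moving coordinates
\begin{equation}\label{coord}
x_1=\lambda\ell s,\qquad x_2=\lambda\ell\vt\eta,\qquad\text{where }\vt=\ep/\lambda^2\le\ep^{1/8}.
\end{equation}
The number $\vt$ is the slope of the layer at $|s|\approx1$. The Jacobian $\ell^2\ep$ is constant in time, and the flow of $-\se\,x_1x_2+\ell^2\ep H$ is, in the variables $(s,\eta)$, the flow of $H$. Since $\beta\kappa=2+\kappa$, the number $R=\lambda\ell/r$ satisfies $R^\kappa=\vt$. The level curves of $\nu^\lambda$ are thus the graphs $\eta=Y^\lambda(s,\xi):=(R\vt)^{-1}Y_*(Rs,\xi)$.

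Fix a smooth, even, positive function $b$ such that $b(s)=|s|^{1+\kappa}$ for $|s|\ge1$ and $\int_0^1(b(s)-s^{1+\kappa})\,ds=0$. At $\lambda=\lambda_n$, define
$$
Y_n(s,\xi)=\xi b(s)+\partial_s\Big[(1-\chi(s))\int_0^s\big(Y^{\lambda_n}(s',\xi)-\xi|s'|^{1+\kappa}\big)\,ds'\Big].
$$
Then $Y_n=Y^{\lambda_n}$ for $|s|\ge2$. By \eqref{ss3}, applied on dyadic intervals,
\begin{equation}\label{Yn}
\|Y_n-\xi b\|_{C^{k+3}(|s|\le\sigma^7)}\preceq\ep^{3/8},\qquad \int_\bR(Y_n-Y^{\lambda_n})\,ds=0\quad\text{for all }\xi.
\end{equation}
In particular $\partial_\xi Y_n>0$. Let $\nu_n(x)$ equal $\delta M(\xi)$ on the graph $\eta=Y_n(s,\xi)$, and zero off these graphs. This is a $C^{k+3}$ function on $\bR^2$. The second lemma carries $\nu_n$ to $\nu_{n+1}$ with a very small force.

\begin{lemma}\label{L2}
For every large $n$ there are, on a time interval of length $n^{-2}$, a smooth function $\lambda(t)$ and a $C^{k+2}$ stream function $\psi$ that vanishes near the endpoints, with the following properties. The velocity $u=\nabla^\perp\psi$ transports $\nu_n$ to $\nu_{n+1}$. If $\nu$ is the transported function and $d=\sigma^6\lambda\ell$, then at all times, with constants independent of $n$:
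\begin{enumerate}[$(i)$]
\item $(\nu,\psi)=(\nu^\lambda,\psi^\lambda)$ outside $B_{4d}$. Also $\ell^2\le4d\le r\le\ell^{1/4}$, $|\se|\lesssim n^3$, and $|\dot\se|\lesssim n^5$.
\item There is a function $\varpi$ supported in $B_{4d}$ such that
$$
\|\cL_\nu u-\nabla(p^\lambda+\varpi)\|_{L^2(\bR^2)}\lesssim\ell^c.
$$
\item In $B_{4d}$, we have $|u|+|\partial_tu|+|u||Du|\lesssim\ell^c$ and $|\cL_\nu u|\lesssim\ell^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cycle consists of ten moves of equal duration. In each move, either $\log\lambda$ changes by $O(n)$, or $\lambda$ is frozen and a prescribed flow is run for unit parameter time. We use a rescaled copy of one fixed smooth time parametrization that is constant near its endpoints. The stream function has the form
$$
\psi=-\se\,x_1x_2+\psi^\circ+\psi^c,\qquad \psi^\circ=\big(1-\chi(|x|/d)\big)\psi_1^\lambda,
$$
with a control $\psi^c$ supported in $B_{4d}$. The inequalities in $(i)$ follow from these choices and the range of $\lambda$.

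\emph{Step 1. A reduction.}
Let $\cH=\{|s|\le\sigma^7,\ |\eta|\le3b(s)\}$. By \eqref{ss3},
\begin{equation}\label{Hcirc}
\|(\ell^2\ep)^{-1}\psi^\circ\|_{C^{k+3}(\cH)}\preceq\vt^{3/4}
\end{equation}
in the variables $(s,\eta)$. We shall check in each move that
\begin{equation}\label{hyp}
\nu=\nu^\lambda\ \text{ near and outside }\partial B_{4d},\qquad \|D\nu\|_{L^2(B_{4d})}\preceq\vt^{-1/2}.
\end{equation}
Then \eqref{ss1} and \eqref{ss2} give
$$
\|\cL_\nu\nabla^\perp\psi^\circ\|_{L^2(B_{4d})}+\|\cL_{\nu^\lambda}\nabla^\perp\psi_1^\lambda\|_{L^2(B_{4d})}+\|D_1\nu^\lambda\|_{L^2(B_{4d})}\preceq\vt^{1/4}\le\ep^{1/32}.
$$
For the linear part of the velocity we use the identity
\begin{equation}\label{lin}
\cL_\nu(\se x_1,-\se x_2)=-\nabla(2\se\nu)+(4\se D_1\nu,0),
\end{equation}
which also holds for $\nu^\lambda\in W^{1,1}_{\rm loc}$. Put $v=\nabla^\perp(-\se\,x_1x_2+\psi^c)$. To prove $(ii)$, it therefore suffices to find $\varpi_0$, equal to $-2\se\nu$ near $\partial B_{4d}$, such that
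\begin{equation}\label{goal}
\|\cL_\nu v-\nabla\varpi_0\|_{L^2(B_{4d})}\lesssim\ell^c.
\end{equation}
One then takes $\varpi=\varpi_0+2\se\nu^\lambda$ in $B_{4d}$.

\emph{Step 2. Three shears.}
Let $\tilde b(s)=2^{-1-\kappa}b(2s)$, and define the odd diffeomorphism $g$ of $\bR$ by $\int_0^{g(s)}\tilde b=\int_0^sb$. Then $g(s)=s$ for $|s|\ge1$ and $|g(s)-s|\le1$. The map
\begin{equation}\label{lift}
(s,\eta)\mapsto\big(g(s),\eta/g'(s)\big)
\end{equation}
sends the graph of $\xi b$ onto that of $\xi\tilde b$. To realize it approximately, use the variables $Z=(s,\vt_n\eta)$, in which
$$
x=\lambda_n\ell\,\Sigma Z,\qquad \Sigma=\operatorname{diag}(\lambda/\lambda_n,\lambda_n/\lambda).
$$
Consider the stream functions
\begin{align*}
K_1(Z)&=\chi(Z_2/\sigma^2)\int_{-\infty}^{Z_1}(g(s)-s)\,ds,\\
K_2(Z)&=-\tfrac12Z_2^2\,\chi(Z_2)\chi(Z_1/\sigma^2),\\
K_3(Z)&=\chi(Z_2/\sigma^2)\int_{-\infty}^{Z_1}(g^{-1}(s)-s)\,ds.
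\end{align*}
As $g$ is odd, they are supported in the square $Q=[-2\sigma^2,2\sigma^2]^2$. Their time-one maps act in succession by
\begin{equation}\label{axis}
(s,0)\mapsto(s,g(s)-s)\mapsto(g(s),g(s)-s)\mapsto(g(s),0).
\end{equation}
The first seven moves are the following.
\begin{enumerate}[(1)]
\item Change $\lambda$ from $\lambda_n$ to $\sigma\lambda_n$.
\item Run the flow of $K_1$.
\item Change $\lambda$ to $\lambda_n/\sigma$.
\item Run the flow of $K_2$.
\item Change $\lambda$ to $\sigma\lambda_n$.
\item Run the flow of $K_3$.
\item Change $\lambda$ to $\lambda_{n+1}$.
\end{enumerate}
Let $K(t,Z)$ be the resulting time-dependent stream function and $\Phi_t$ its flow. The spatial derivatives of $\Phi_t^{\pm1}$ are bounded uniformly in $n$.

Until the end of Step 4, we take $\lambda_n\ell$ as the unit of length. This does not change the norm in \eqref{goal}. Let $\phi_t=\Sigma\Phi_t$ and $V=\partial_t\phi_t\circ\phi_t^{-1}$. During the move in which $K_i$ is used, $K_i(\Sigma^{-1}x)$ is a fixed smooth compactly supported function of $x/\sigma$. During the other moves $V$ is linear. Hence
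\begin{equation}\label{cheap}
\|D^2V\|_{L^2(\bR^2)}\lesssim n^2\sigma^{-2}\lesssim\ell^c.
\end{equation}

\emph{Step 3. The shear correction inside the layer.}
While the layer is bent, its shear rate must be adjusted so that the traction is constant across it. Let $A(t,s)$ and $\sN(t,s)$ be the values at $\phi_t(s,0)$ of $DV$ and of the gradient of the second component of $\phi_t^{-1}$. Set
$$
\sa(t,s)=|\sN|^{-4}\,\sN^\perp\cdot(A+A^\top)\sN.
$$
The functions $A$, $\sN$, $|\sN|^{-1}$, $\sa$, and their derivatives are $\preceq1$. For $|s|\ge2\sigma^2$, $A$ is diagonal and $\sN$ is vertical, so $\sa=0$. Define $\Xi$ and $h$ by
\begin{gather*}
\Xi''=\frac1{1+\delta M}-1,\qquad \Xi(0)=\Xi'(0)=0,\\
h(t,Z)=\vt_n^2\,b(Z_1)^2\,\sa(t,Z_1)\,\Xi\Big(\frac{Z_2}{\vt_nb(Z_1)}\Big)\chi(Z_2).
\end{gather*}
In the first seven moves we take $\psi^c=(K+h\circ\Phi_t^{-1})(Z)$. It is supported in $\Sigma Q\subset B_d$, where $\psi^\circ=0$.

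In the variables $Z$, the flow of $\psi$ is then $\Phi_t\circ X_t$, where $X_t$, written in the variables $(s,\eta)$, is the flow of $\vt_n^{-1}h$ plus the function in \eqref{Hcirc}. In these moves $\vt\le\sigma^2\vt_n$, so this sum is $\preceq\ep^{3/8}$ in $C^{k+3}(\cH)$. By Gronwall's inequality,
\begin{equation}\label{X}
\|X_t-\mathrm{id}\|_{C^{k+2}(\cH')}\preceq\ep^{3/8},\qquad \cH'=\{|s|\le5\sigma^6,\ |\eta|\le\tfrac52b(s)\}.
\end{equation}
In particular, points of the level curves that start in $\{|s|\ge\frac52\sigma^6\}$ stay in $\{|s|>2\sigma^6\}$, where $u=u^\lambda$. The other points stay in $\{|s|<3\sigma^6\}$. So the level curves coincide with those of $\nu^\lambda$ for $|s|\ge3\sigma^6$. With \eqref{Yn}, this proves \eqref{hyp} for these moves.

\emph{Step 4. The force in the first seven moves.}
Here $v=V+\nabla^\perp(h\circ\phi_t^{-1})$. Put $\zeta=\phi_t^{-1}(x)$ and $\bar\xi=\zeta_2/(\vt_nb(\zeta_1))$, and evaluate $A$, $\sN$, and $\sa$ at $(t,\zeta_1)$. We choose
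$$
\varpi_0=2\nu\,|\sN|^{-2}\,\sN\cdot A\sN,
$$
which equals $-2\se\nu$ near $\partial B_{4d}$. Let $U=B_{4d}\cap\{|\bar\xi|\le3\}$. We have $|U|\preceq\vt_n$ and $|B_{4d}|\preceq1$.

In $B_{4d}\setminus U$, both $\nu$ and $\varpi_0$ vanish. Since $\Xi$ is affine on each side of $[-1,1]$, the derivatives of $h\circ\phi_t^{-1}$ are $\preceq\vt_n$ there. By \eqref{cheap}, this set contributes $O(\ell^c)$ to \eqref{goal}.

Call a function $F$ on $U$ negligible if $|F|\preceq\vt_n^{3/4}$ and $|DF|\preceq\vt_n^{-1/4}$. In that case $\|DF\|_{L^2(U)}\preceq\vt_n^{1/4}$. The property is preserved under multiplication by a function that is $\preceq1$ and has gradient $\preceq\vt_n^{-1}$. By \eqref{Yn}, \eqref{X}, and the definition of $h$, the differences
$$
\nu-\delta M(\bar\xi),\qquad Dv-A-\sa\,\Xi''(\bar\xi)\,\sN^\perp\otimes\sN
$$
are negligible. Thus, up to a negligible term, $2(1+\nu)\bD v-\varpi_0\mathrm{Id}$ equals
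$$
\sS(\zeta_1,\bar\xi)=(1+\delta M)\big[A+A^\top+\sa\,\Xi''(\sN^\perp\otimes\sN+\sN\otimes\sN^\perp)\big]-2\delta M\,\frac{\sN\cdot A\sN}{|\sN|^2}\,\mathrm{Id}.
$$
The choice of $\sa$ and $\Xi$ gives
$$
\sN\cdot\sS\sN=2\,\sN\cdot A\sN,\qquad \sN^\perp\cdot\sS\sN=\sN^\perp\cdot(A+A^\top)\sN.
$$
Neither expression depends on $\bar\xi$, so $(\partial_{\bar\xi}\sS)\sN=0$. On $U$ we also have $|\nabla\bar\xi-\sN/(\vt_nb)|\preceq1$. Hence $|\dv\sS|\preceq1$ on $U$, and $\|\dv\sS\|_{L^2(U)}\preceq\vt_n^{1/2}$. This proves \eqref{goal} for the first seven moves.

\emph{Step 5. Removing the error.}
After the seventh move, $\Phi_t$ preserves area and acts on the axis by \eqref{axis}. By Taylor's formula, in the variables $(s,\eta)$ it differs from \eqref{lift} by a term $\preceq\vt_n$ in $C^{k+2}(\cH)$. In view of \eqref{Yn} and \eqref{X}, the level curves are again graphs $\eta=\hat Y(s,\xi)$. The level curves of $\nu_{n+1}$ are the graphs of $\tilde Y(s,\xi)=2^{-1-\kappa}Y_{n+1}(2s,\xi)$. Both functions equal $Y^{\lambda_{n+1}}$ for $|s|\ge3\sigma^6$, and
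$$
\|\hat Y-\xi\tilde b\|_{C^{k+2}(|s|\le4\sigma^6)}+\|\tilde Y-\xi\tilde b\|_{C^{k+2}(|s|\le4\sigma^6)}\preceq\ep^{3/8}.
$$

Consider the integral $\int\eta\,ds$ along a transported curve between $s=-4\sigma^6$ and $s=4\sigma^6$. Its time derivative is the difference of the values of the stream function at the two endpoints. These values are the same for the curves of $\nu$ and of $\nu^\lambda$. By \eqref{Yn} for $n$ and for $n+1$, we conclude that
$$
\int_\bR(\tilde Y-\hat Y)\,ds=0\quad\text{for all }\xi.
$$
Lemma \ref{A2} gives a stream function $J$, supported in $\cH'\cap\{|s|\le3\sigma^6\}$, with $\|J\|_{C^{k+2}}\preceq\ep^{3/8}$, whose flow carries the present state exactly to $\nu_{n+1}$.

At the present slope this flow would need too large a force, so we run it where the layer is less slender. The last three moves are as follows.
\begin{enumerate}[(1)]
\setcounter{enumi}{7}
\item Change $\lambda$ from $\lambda_{n+1}$ to $\ep^{7/16}$, with $\psi^c=0$. Let $X$ be the resulting flow map in the variables $(s,\eta)$.
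\item Run the flow of $\psi^c=\ell^2\ep\,J\circ X^{-1}$.
\item Change $\lambda$ back to $\lambda_{n+1}$, with $\psi^c=0$.
\end{enumerate}
Since $\psi^\circ$ is $\dot\lambda$ times a function of $(\lambda,x)$, the flow map of the tenth move is $X^{-1}$. The three moves together therefore have the same effect as the flow of $J$, and the cycle ends at $\nu_{n+1}$.

By \eqref{Hcirc}, the flow maps of the eighth move differ from the identity by a term $\preceq\ep^{3/32}$ in $C^{k+2}(\cH')$. So, throughout the last three moves, $\nu=\nu^\lambda$ for $|s|\ge3\sigma^6+1$. Inside $B_{4d}$, $\nu$ is supported in $\cH$ and its gradient in $(s,\eta)$ is $\preceq1$. By \eqref{coord}, we obtain \eqref{hyp} and $\|D_1\nu\|_{L^2(B_{4d})}\preceq\vt^{1/2}$.

In the eighth and tenth moves, \eqref{goal} now follows from \eqref{lin} with $\varpi_0=-2\se\nu$. In the ninth move, $\se=0$ and $\vt=\ep^{1/8}$, and \eqref{coord} gives
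$$
|D^2\psi^c|\preceq\ep^{3/8}\vt^{-1},\qquad \|D^3\psi^c\|_{L^2}\preceq\ep^{3/8}\vt^{-3/2}.
$$
Thus $\|\cL_\nu v\|_{L^2}\preceq\ep^{3/8}\vt^{-3/2}=\ep^{3/16}$, which is \eqref{goal} with $\varpi_0=0$. Assertions $(i)$ and $(ii)$ are proved.

\emph{Step 6. Pointwise bounds.}
In the original unit of length, the formulas for $\psi^c$ and Lemma \ref{L1} $(ii)$ show that in every move
$$
|u|+|\partial_tu|\preceq\ell,\qquad |Du|\preceq1,\qquad |D^2u|+|D\nu|\preceq(\lambda\ell\vt)^{-1}\quad\text{in }B_{4d}.
$$
Here $\partial_t\nabla\psi^\circ$ involves at most two derivatives of $\Psi$. Likewise, a space or time derivative of $h\circ\phi_t^{-1}$ costs at most one factor $\vt_n^{-1}$, while $h$ carries the factor $\vt_n^2$. Since $\sigma^{C'}\le\ell^{-1/100}$ and $\lambda\ell\vt\ge\ell^2$, we obtain $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{M2}]
Fix a large $n_0$, and let $x_2=Y(x_1,\xi)$ be the level curves of $\nu_{n_0}$ in the original variables. Choose $\varphi\in C_0^\infty((2,\infty))$ with $\int\varphi=1$, and set
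$$
\bar Y(x_1,\xi)=\xi+\chi(x_1)\big(Y(x_1,\xi)-\xi\big)-\varphi(x_1)\int_\bR\chi(s)\big(Y(s,\xi)-\xi\big)\,ds.
$$
If $\|\varphi\|_{L^\infty}$ is small, then $\partial_\xi\bar Y>0$. Apply Lemma \ref{A2} to the families $\xi$ and $\bar Y$. After a change of time, we get a compactly supported flow on $[0,1]$, at rest near both endpoints, which carries $\delta M(x_2)$ to a function equal to $\nu_{n_0}$ in $B_1$.

Starting at $t=1$, concatenate the cycles of Lemma \ref{L2} for $n\ge n_0$. This defines $(\tilde\nu,\tilde\psi)$ on $[1,T)$, where $T=1+\sum_{n\ge n_0}n^{-2}$. On this interval let
$$
u=\nabla^\perp\big(\chi(|x|)\tilde\psi\big),
$$
and continue $\nu$ by transport along $u$. Then $\nu,u\in C^k([0,T)\times\bR^2)$. During the $n$th cycle, Lemma \ref{L1} $(ii)$ and Lemma \ref{L2} $(i)$, $(iii)$ give
\begin{equation}\label{outer}
\big\||u|+|\partial_tu|+|u||Du|\big\|_{L^\infty(\bR^2)}+\|u\|_{C^2(|x|\ge1/4)}\lesssim\ell^c+n^6r^\gamma\lesssim\ell^c.
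\end{equation}
We take $n_0$ so large that no particle travels farther than $1/8$ after time $1$. Then $\nu=\tilde\nu$ in $B_{3/4}$. Moreover, by \eqref{outer}, $D\nu$ stays bounded in $\{|x|\ge1/2\}$ up to time $T$.

On the annulus $\{1/2\le|x|\le2\}$, it follows that $|\cL_\nu u|\lesssim\ell^c$. There we also have $|p^\lambda|+|\nabla p^\lambda|\lesssim\ell^c$, after subtracting a constant from $p^\lambda$. Using Lemma \ref{L2} $(ii)$ in $B_{1/2}$, we get
$$
\|f\|_{L^2}\le\big\|\cL_\nu u-\nabla\big(\chi(|x|)(p^\lambda+\varpi)\big)\big\|_{L^2}\lesssim\ell^c.
$$
By Lemma \ref{L1} $(ii)$ and Lemma \ref{L2}, we also have $\|f\|_{L^4}\lesssim\|\cL_\nu u\|_{L^4}\lesssim\ell^{-C}$. H\"older's inequality gives $q>2$, independent of $n$, such that $\|f\|_{L^q}\lesssim2^{-cn}$. Together with \eqref{outer}, this proves $(a)$.

Finally, $\nu(t,x)=\nu_*(x/r)$ for $r\le|x|\le1/2$, and $r\to0$ as $t\to T$. By Lemma \ref{L1}, $\nu_*=0$ where $|y_2|\ge|y_1|$, and $\nu_*\ge\delta/2$ where $|y_1|\ge1$ and $|y_2|\le c|y_1|$. This proves $(b)$.
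\end{proof}

\subsection{Proof of Theorem \ref{M1}}
Choose $\bar\rho>0$ with $\mu'(\bar\rho)\ne0$, and let $\mu^{-1}$ be the local inverse of $\mu$ near $\bar\rho$. Take $(\nu,u)$ from Theorem \ref{M2} with $\delta$ small. For $a,\Lambda>0$, the pair
$$
\nu\big(at,(x-x_0)/\Lambda\big),\qquad a\Lambda\,u\big(at,(x-x_0)/\Lambda\big)
$$
again satisfies the transport equation. Fix $x_0\in\Omega$ and $\Lambda$ so that the velocity is supported in a compact subset of $\Omega$, and choose $a$ so that the final time is the given $T$. We keep the notation $(\nu,u)$ for the rescaled pair, and set
\begin{gather*}
\rho=\mu^{-1}\big(\mu(\bar\rho)(1+\nu)\big),\qquad \nabla p=\mu(\bar\rho)(\mathrm{Id}-\bP)\cL_\nu u,\\
f=\rho(\partial_tu+u\cdot\nabla u)-\mu(\bar\rho)\bP\cL_\nu u.
\end{gather*}
Then \eqref{NS} holds. The initial density is smooth, depends only on $x_2$, is independent of $T$, and differs from $\bar\rho$ by $O(\delta)$. Since $k\ge3$, $f$ and $\nabla p$ are continuous on $[0,T)\times\overline\Omega$. By Theorem \ref{M2} $(a)$, $f$ extends to an element of $C([0,T];L^q)$ with $f(T)=0$. Its two terms scale like $a^2$ and $a$, which gives the stated bound.

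Assertion $(a)$ follows from Theorem \ref{M2} $(b)$ and Fatou's lemma. By the Poincar\'e inequality, each small dyadic annulus around $x_0$ contributes at least a fixed constant to $\|D\rho(t)\|_{L^2}^2$ once $t$ is close to $T$. Hence $\|D\rho(t)\|_{L^2}\to\infty$. Since
$$
\|D\rho(t)\|_{L^2}\le\|D\rho_0\|_{L^2}\exp\int_0^t\|Du(t')\|_{L^\infty}\,dt',
$$
assertion $(b)$ follows. \qed

\section{Appendix}

This section contains the auxiliary results quoted above. In the first one, $\|\cdot\|_j$ and $N$ are as in the proof of Lemma \ref{L1}.

\begin{lemma}\label{A1}
Let $G(\theta,\eta)$ be supported in a strip $\{|\eta|\le\eta_0\}$ with $\eta_0<20$, and suppose that $\Lambda(j):=\int_{-\infty}^j\|G\|_i\,di\le1$ for all $j$. There is a unique $C^1$ solution of $\partial_\theta\xi+G\,\partial_\eta\xi=0$ such that $\xi-\eta\to0$ uniformly as $\theta\to-\infty$. It satisfies $\|\xi-\eta\|_j\lesssim\Lambda(j+2)$.
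\end{lemma}

\begin{proof}
We have
$$
\|G\|_j+\int_{-\infty}^{j+1}\|G(\theta)\|_{H^N_\eta}\,d\theta\lesssim\Lambda(j+2).
$$
Every characteristic thus has a limit as $\theta\to-\infty$, and $\xi$ must equal this limit. This gives uniqueness.

The function $\xi_1=\xi-\eta$ has to solve $\partial_\theta\xi_1+G\,\partial_\eta\xi_1=-G$, and the usual energy estimate reads
$$
\frac d{d\theta}\|\xi_1\|_{H^N_\eta}\lesssim\|G\|_{H^N_\eta}\big(1+\|\xi_1\|_{H^N_\eta}\big).
$$
Solving with zero data at $\theta_0$ and letting $\theta_0\to-\infty$, we obtain a solution with $\|\xi_1(\theta)\|_{H^N_\eta}\lesssim\Lambda(j+2)$ for $\theta\le j+1$. On $(j-1,j+1)$ we have $\|\partial_\theta^iG\|_{L^\infty_\theta H^{N-1-i}_\eta}\lesssim\|G\|_j$ for $i<N$. Differentiating the equation in $\theta$ and using the product rule in Sobolev spaces, we find by induction that $\|\partial_\theta^i\xi_1\|_{L^\infty_\theta H_\eta^{N-i}}\lesssim\Lambda(j+2)$ for $i\le N$.
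\end{proof}

\begin{lemma}\label{A2}
Let $j\ge2$, and let $Y_0,Y_1\in C^j(\bR\times[-2,2])$ have positive derivatives in $\xi$. Suppose that $Y_0=Y_1$ for $|s|\ge S$ and that $\int_\bR(Y_1-Y_0)\,ds=0$ for every $\xi$. For $t\in[0,1]$, put $Y_t=(1-t)Y_0+tY_1$ and
$$
J\big(t,s,Y_t(s,\xi)\big)=\chi(\xi)\int_{-\infty}^s(Y_1-Y_0)(s',\xi)\,ds',
$$
with $J=0$ off these graphs. Then $J$ is a compactly supported $C^j$ function that vanishes for $|s|\ge S$. For $|\xi|\le1$, its flow carries the graph of $Y_0(\cdot,\xi)$ onto the graph of $Y_t(\cdot,\xi)$.
\end{lemma}

\begin{proof}
The regularity follows from the inverse function theorem, and the support property from the integral condition. A moving graph $\eta=Y(t,s)$ is transported by $\nabla^\perp J$ if and only if
$$
\partial_tY=\partial_sJ+\partial_\eta J\,\partial_sY=\frac d{ds}J\big(t,s,Y(t,s)\big).
$$
For $|\xi|\le1$, this holds by the definition of $J$.
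\end{proof}

\begin{lemma}\label{A3}
Let $(\rho,u)$ be the solution in Theorem \ref{M1}, and let $T'<T$. Suppose that $(\tilde\rho,\tilde u)$ solves \eqref{NS} on $[0,T']$ with the same data and force, that $\tilde\rho\in L^\infty(0,T';W^{1,q})$ is bounded away from zero, and that $\tilde u\in L^2(0,T';H^2)\cap H^1(0,T';L^2)$. Then $(\tilde\rho,\tilde u)=(\rho,u)$.
\end{lemma}

\begin{proof}
Put $\varrho=\tilde\rho-\rho$ and $v=\tilde u-u$. Then $\partial_t\varrho+\tilde u\cdot\nabla\varrho=-v\cdot\nabla\rho$ and, up to a gradient,
\begin{multline*}
\tilde\rho(\partial_tv+\tilde u\cdot\nabla v)-\dv(2\mu(\tilde\rho)\bD v)\\
=-\varrho(\partial_tu+u\cdot\nabla u)-\tilde\rho\,v\cdot\nabla u+\dv\big(2(\mu(\tilde\rho)-\mu(\rho))\bD u\big).
\end{multline*}
The first derivatives of $\rho$ and $u$ are bounded on $[0,T']$. Testing the two equations with $\varrho$ and $v$, and using the inequalities of Korn and Young, we obtain
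$$
\frac d{dt}\int_\Omega\big(\varrho^2+\tilde\rho|v|^2\big)\,dx\lesssim\int_\Omega\big(\varrho^2+\tilde\rho|v|^2\big)\,dx.
$$
Gronwall's inequality gives $\varrho=0$ and $v=0$.
\end{proof}

\end{document}
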